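\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\K}{\mathbf K}
\newcommand{\kk}{\mathbf k}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Hom}{\operatorname{Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\title{Virtual embeddings of three-manifold groups into $\SL_4(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated fundamental group of a three-manifold. We prove that a subgroup of finite index of $\Gamma$ embeds in $\SL_4(\C)$. Thus the dimension proposed by Thurston is correct over $\C$ up to finite index, and it cannot be lowered. For graph manifolds we obtain embeddings in $\SL_4(\R)$. The representations are deformations of representations that are reducible on every piece of the JSJ decomposition. Hyperbolic pieces are matched along tori by mixing Galois conjugates of their holonomies in a finite cover.
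\end{abstract}

\section{Introduction}

Let $M$ be a connected three-manifold whose fundamental group $\Gamma$ is finitely generated.

\begin{definition}
The group $\Gamma$ \emph{virtually embeds} in a group $G$ if some subgroup of finite index of $\Gamma$ is isomorphic to a subgroup of $G$.
\end{definition}

Thurston asked whether $\Gamma$ always embeds in $\GL_4(\R)$ \cite[Problem~3.33(A)]{Kir}. Button \cite{But14} found closed graph manifolds whose groups have no faithful four-dimensional representation over any field. On the other hand, $\Gamma$ is now known to be linear. For nonpositively curved manifolds this follows from virtual specialness \cite{Ago,Wis21,Liu,PW}. The remaining graph manifolds were recently treated by Wu and Ye \cite{WY} and by Wise \cite{Wis26a}. Wise shows that the group of a closed non-geometric graph manifold virtually embeds in $\GL_5(\Q[u])$.

When the JSJ decomposition is nontrivial and has a hyperbolic piece, the known proof of linearity goes through a right-angled Artin group and gives no control on the dimension. So the following form of Thurston's problem remains.

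\begin{question}\label{q:main}
Is there an integer $n$, independent of $M$, such that $\Gamma$ virtually embeds in $\GL_n(\C)$? Is $n=4$ enough?
\end{question}

Both parts have a positive answer.

\begin{thm}\label{thm:main}
Every finitely generated three-manifold group virtually embeds in $\SL_4(\C)$.
\end{thm}

To our knowledge, no bound valid for all three-manifolds was known. The dimension is optimal, as the group of the unit tangent bundle of a closed hyperbolic surface does not virtually embed in $\GL_3$ of any field (Proposition~\ref{prop:lower}).

In the absence of cusped hyperbolic pieces the representations are real.

\begin{thm}\label{thm:real}
Let $M$ be a closed orientable three-manifold. Assume that no prime summand of $M$ has a hyperbolic JSJ piece with nonempty boundary. Then $\pi_1(M)$ virtually embeds in $\SL_4(\R)$.
\end{thm}

This applies to all closed graph manifolds. It lowers the dimension of Wise's real representations from five to four, and it shows that Button's examples have finite covers for which Thurston's question has a positive answer. For general $M$, Theorem~\ref{thm:main} gives a virtual embedding in $\SL_8(\R)$, and we do not know whether $\SL_4(\R)$ suffices. We do not bound the index of the subgroup, so we obtain no uniform dimension for $\Gamma$ itself.

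Heusener and Porti \cite{HP} deform a sum of two representations of a knot group along a pair of opposite extension classes, with cup products as the obstructions. Two steps of our proof resemble this mechanism. On a Seifert piece, the cup product of two opposite classes cancels an Euler number. On the whole manifold, we deform along classes supported on the JSJ tori, which are unobstructed, and the deformed representation is faithful.

The main difficulty is to find a representation to deform. Each piece has a natural two-dimensional representation, which acts on a boundary torus $T$ by unipotent matrices, through a class $\xi\in H^1(T;\C)$. To glue in dimension four, each piece must also reproduce the classes of its neighbours. If the neighbour is hyperbolic, its class is not real, and Poincar\'e duality can prevent this in every finite cover (Section~\ref{sec:example}). We therefore let different lifts of the neighbour carry different Galois conjugates of its holonomy. The mean of the conjugate classes is rational, and this leads to the next result.

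\begin{thm}\label{thm:boundary}
Let $N$ be a compact orientable three-manifold with boundary tori $T_1,\dots,T_k$, $k\ge1$, whose interior is hyperbolic of finite volume. Let $\kk\subset\C$ be a finite Galois extension of $\Q$ whose group $X$ has order at least five. For each $i$, let $\xi_i\in H^1(T_i;\kk)$ be either a nonzero rational class or an injective homomorphism $\pi_1(T_i)\to\kk$.

Then there are a finite cover $N'$ of $N$, a label $\ell(T')\in X$ for each boundary torus $T'$ of $N'$, and classes $y_r\in H^1(N';\C)$, $r\in X$, with the following property. If $T'$ covers $T_i$, then $y_r|_{T'}$ is a nonzero multiple of the pull-back of the Galois conjugate $r\ell(T')\,\xi_i$.
\end{thm}

Three ideas are borrowed. Deformation along a splitting is the bending of Johnson and Millson \cite{JM}, and the proof of faithfulness by a leading coefficient goes back to Nisnevi\v c and Shalen \cite{Nis,Sha}. Two-dimensional unipotent blocks attached to slopes, combined with degree growth, appear in Wise's work on tubular groups \cite{Wis26b}. The commutator argument of Lemma~\ref{lem:words} is that of Maurer--Rhodes and Barrington \cite{MR,Bar}.

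Section~\ref{sec:prelim} lists the results on three-manifolds that we use. Section~\ref{sec:tree} contains the deformation argument, and Section~\ref{sec:seifert} treats Seifert pieces. Theorem~\ref{thm:boundary} is prepared in Section~\ref{sec:hyp} and proved in Section~\ref{sec:values}. Theorems~\ref{thm:main} and~\ref{thm:real} are proved in Section~\ref{sec:embedding}. Section~\ref{sec:lower} gives the lower bound, and Section~\ref{sec:example} discusses two figure-eight knot exteriors glued together.

\section{Three-manifold groups}\label{sec:prelim}

We first fix notation. The letter $\K$ stands for $\R$ or $\C$. Cohomology classes and representations keep their names when pulled back to a cover. For a class $\xi\in H^1(Y;\K)=\Hom(\pi_1(Y),\K)$ we write
\[
U(\xi)\colon\gamma\mapsto\begin{pmatrix}1&\xi(\gamma)\\0&1\end{pmatrix}.
\]
For $s\neq0$, the representations $U(\xi)$ and $U(s\xi)$ are equivalent. A \emph{hyperbolic piece} is a manifold $N$ as in Theorem~\ref{thm:boundary}. A \emph{product piece} is a manifold $\Sigma\times S^1$, where $\Sigma$ is a compact orientable surface of positive genus with nonempty boundary.

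\paragraph{Decompositions and covers.} Our general reference is \cite{AFW}.

\begin{enumerate}
\item[(P1)] A closed orientable prime three-manifold is either geometric or has a finite cover of the following form. Each JSJ piece is a hyperbolic piece or a product piece, and if a JSJ torus has product pieces on both sides, the two fibres are not parallel in it. This form passes to finite covers.
\item[(P2)] Let $M$ be of this form, and choose a finite cover $N_v'$ of each piece $N_v$. Then $M$ has a finite cover in which every piece over $N_v$ covers $N'_v$. Indeed, $\pi_1(M)$ induces the full profinite topology on the groups of the pieces \cite[Theorem~A]{WZ}.
\end{enumerate}

\paragraph{Hyperbolic pieces.} Let $N$ be a hyperbolic piece.

\begin{enumerate}
\item[(P3)] Let $s_i$ be an essential simple closed curve on $T_i$. For large $n$, the group $\Lambda=\pi_1(N)/\langle\!\langle s_1^n,\dots,s_k^n\rangle\!\rangle$ is a cocompact lattice in $\mathrm{PSL}_2(\C)$, in which each $\pi_1(T_i)$ has infinite image \cite{Thu79}. If $\gamma\in\Lambda$ has infinite order, then some subgroup of finite index has a homomorphism to $\Z$ that is nonzero on a power of $\gamma$ \cite{Ago,HW}.
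\item[(P4)] The unit ball of the Thurston norm on $H^1(N;\R)$ is a compact rational polytope. A nonzero integral class with finitely generated kernel lies in the cone over the interior of a top-dimensional face \cite{Sta,Thu86}.
\item[(P5)] A finitely generated subgroup of $\pi_1(N)$ is either geometrically finite or commensurable with the fibre group of a finite cover of $N$ that fibres over the circle. This follows from tameness and Canary's covering theorem; see \cite[Chapter~4]{AFW}.
\item[(P6)] If $A,B\le\pi_1(N)$ are finitely generated and $g\notin AB$, then $g\notin ABK$ for some normal subgroup $K$ of finite index \cite{MM}.
\end{enumerate}

\paragraph{Holonomies.} The holonomy of a hyperbolic piece, or of a hyperbolic surface of finite area, lifts to $\SL_2(\C)$, respectively $\SL_2(\R)$. For a hyperbolic piece it is defined over a number field, by rigidity. Peripheral elements have trace $\pm2$. The matrix entries lie in a finitely generated ring, which maps onto a finite field of odd characteristic. In the corresponding congruence subgroup no element has trace $-2$. So after passing to a finite cover, all peripheral elements are unipotent.

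\section{Deformations along a tree}\label{sec:tree}

In this section we turn a representation that is faithful on a vertex group into a faithful one, without changing its dimension.

\begin{lemma}\label{lem:bend}
Let a countable group $G$ act without inversions on a tree, and let $\rho_0\colon G\to\GL_n(\K)$ be faithful on the stabilizer of a vertex $o$. Assume that a vector $v_\varepsilon$ and a covector $f_\varepsilon$ are assigned equivariantly to each edge $\varepsilon$, so that
\[
f_\varepsilon(v_\varepsilon)=0,\qquad f_\varepsilon(v_{\varepsilon'})\neq0\quad\text{if $\varepsilon\neq\varepsilon'$ share a vertex.}
\]
Then there is a faithful representation $\rho\colon G\to\GL_n(\K)$ with $\det\rho=\det\rho_0$.
\end{lemma}

\begin{proof}
Orient the edges $G$-invariantly and set $D_\varepsilon=v_\varepsilon\otimes f_\varepsilon$, so that $D_\varepsilon^2=0$. For vertices $p,q$ joined by the geodesic $\varepsilon_1,\dots,\varepsilon_m$, put
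\[
t(p,q)=(1\pm xD_{\varepsilon_1})\cdots(1\pm xD_{\varepsilon_m}),
\]
where $x$ is a variable and each sign records whether the geodesic follows the orientation of the edge. Then $t(p,q)t(q,r)=t(p,r)$ and $t(\gamma p,\gamma q)=\rho_0(\gamma)t(p,q)\rho_0(\gamma)^{-1}$. Hence
\[
\rho_x(\gamma)=t(o,\gamma o)\,\rho_0(\gamma)
\]
is a representation over $\K[x]$, with the same determinant as $\rho_0$. It equals $\rho_0$ on the stabilizer of $o$. If the geodesic from $o$ to $\gamma o$ has length $m\geq1$, the coefficient of $x^m$ in $\rho_x(\gamma)$ is
\[
\pm f_{\varepsilon_1}(v_{\varepsilon_2})\cdots f_{\varepsilon_{m-1}}(v_{\varepsilon_m})\,(v_{\varepsilon_1}\otimes f_{\varepsilon_m})\,\rho_0(\gamma)\neq0 .
\]
So each $\gamma\neq1$ lies in the kernel for only finitely many values of $x$. Since $G$ is countable, some value in $\K$ gives a faithful representation.
\end{proof}

If $\xi,\eta\neq0$, the fixed vectors of $U(\xi)\oplus U(\eta)$ form a plane. We call it the \emph{fixed plane}. The group also acts trivially on the quotient by this plane.

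\begin{prop}\label{prop:glue}
Let $G$ be the fundamental group of a finite graph of countable groups, and let $\rho_v\colon G_v\to\SL_4(\K)$ be faithful representations of the vertex groups. Assume the following.
\begin{enumerate}
\item[(a)] The two restrictions to each edge group are equivalent to the same representation $U(\xi)\oplus U(\eta)$, with $\xi,\eta\neq0$.
\item[(b)] The groups of distinct edges at a vertex $v$ of the Bass--Serre tree have distinct fixed planes under $\rho_v$.
\end{enumerate}
Then $G$ virtually embeds in $\SL_4(\K)$.
\end{prop}

\begin{proof}
By (a), we can conjugate the $\rho_v$ so that they agree along a maximal tree of the graph. We send each stable letter to an intertwiner, scaled to have determinant $\pm1$. This defines $\rho_0\colon G\to\GL_4(\K)$, with $\det\rho_0=\pm1$, whose restriction to each vertex group is conjugate to the given representation.

Let $\Pi_\varepsilon$ be the fixed plane of an edge $\varepsilon$ of the Bass--Serre tree. For one edge in each orbit, choose a vector $v_\varepsilon\in\Pi_\varepsilon$ and a covector $f_\varepsilon$ that vanishes on $\Pi_\varepsilon$. Both are fixed by the edge group, so the choice extends equivariantly. These choices form a finite-dimensional vector space.

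If $\varepsilon\neq\varepsilon'$ share a vertex, then $\Pi_{\varepsilon'}\not\subset\Pi_\varepsilon$ by (b). Vectors and covectors are chosen independently, so $f_\varepsilon(v_{\varepsilon'})$ is a nonzero polynomial on the space of choices, even when the two edges lie in the same orbit. Choose a point at which none of these countably many polynomials vanishes. Then apply Lemma~\ref{lem:bend} and pass to the kernel of the determinant.
\end{proof}

\begin{remark}
If $\rho_0=\alpha\oplus\beta$, the derivative of $\rho_x$ at $x=0$ has components in $Z^1(G;\Hom(\beta,\alpha))$ and $Z^1(G;\Hom(\alpha,\beta))$. They play the role of the cocycles $d_\pm$ of \cite{HP}. This is the situation of Section~\ref{sec:example}.
\end{remark}

The next statement is classical \cite{Nis,Sha}. We recover it over both fields.

\begin{cor}\label{cor:free}
If the finitely generated groups $G_1,\dots,G_k$ virtually embed in $\SL_4(\K)$, then so does their free product.
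\end{cor}

\begin{proof}
By Selberg's lemma, each $G_i$ has a torsion-free normal subgroup $G_i'$ of finite index that embeds. The kernel of $G_1*\dots*G_k\to\prod G_i/G_i'$ is a free product of finitely many copies of the $G_i'$ and of $\Z$. So we may assume that all the $G_i$ are torsion-free subgroups of $\SL_4(\K)$. In particular they contain no nontrivial scalar.

Write the free product as a star of groups with trivial central group, and let $\rho_0$ extend the inclusions. To the $i$-th edge assign $v=h_ie_1$ and $f=e_2^*h_i^{-1}$, with $h_i\in\GL_4(\K)$. Thus $(v,f)$ is any pair of a nonzero vector and a nonzero covector with $f(v)=0$. At the central vertex, the conditions of Lemma~\ref{lem:bend} involve two independent $h_i$. At the other vertices they read $f(av)\neq0$ for $1\neq a\in G_i$, and this holds for some $h_i$ because $a$ is not scalar. So we need countably many nonzero rational functions of the $h_i$ not to vanish, which can be arranged.
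\end{proof}

\section{Seifert pieces}\label{sec:seifert}

We show here that a product piece can reproduce any classes that do not vanish on its fibre. The same construction treats closed circle bundles.

Let $\Sigma$ be a compact orientable surface of genus $g\geq1$ with $k\ge0$ boundary components, whose interior has a hyperbolic metric of finite area. Let $W\colon\pi_1(\Sigma)\to\SL_2(\R)$ be a lift of the holonomy whose peripheral elements are unipotent. Let $Q\to\Sigma$ be an oriented circle bundle.

\begin{prop}\label{prop:seifert}
For each boundary torus $T$ of $Q$, let $\eta_T\in H^1(T;\K)$ be nonzero on the fibre. Then there is a faithful representation $\rho\colon\pi_1(Q)\to\SL_4(\K)$ whose restriction to each $T$ is equivalent to $W\oplus U(\eta_T)$. Distinct maximal peripheral subgroups have distinct fixed planes.
\end{prop}

\begin{proof}
We also write $W$ for the flat $\K^2$-bundle over $\Sigma$. Scale each $\eta_T$ to take the value $1$ on the fibre. Choose a $\K$-valued one-form $\omega$ on $Q$ that differs from a connection form by a form from $\Sigma$, has integral $1$ along the fibres, and is closed and represents $\eta_T$ near each $T$. Then $d\omega$ is the pull-back of a two-form $\Omega$ with compact support in the interior of $\Sigma$.

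We have $\dim H^1(\Sigma;W^*)=2(2g-2+k)$, and each boundary circle has one-dimensional $H^1$ with coefficients in $W^*$. So the kernel of the restriction to the boundary has dimension at least $4g-4+k$, which is positive. A nonzero class in this kernel is represented by a closed $W^*$-valued one-form $b$ with compact support in the interior. By Poincar\'e duality there is a closed $W$-valued one-form $a$, also with compact support, such that $\int b\wedge a\neq0$.

Multiply $a$ by a scalar, possibly zero, so that $\int(\Omega+b\wedge a)=0$. Then $\Omega+b\wedge a=-dc_0$ for a one-form $c_0$ with compact support. With $c=\omega+c_0$ we get $dc+b\wedge a=0$ on $Q$. This equation says that adding
\[
\begin{pmatrix}0&b&c\\0&0&a\\0&0&0\end{pmatrix}
\]
to the flat connection on $\K\oplus W\oplus\K$ gives a flat connection. Let $\rho$ be its holonomy.

Near the boundary $a=b=0$ and $c=\omega$, so $\rho$ restricts to $W\oplus U(\pm\eta_T)$. The subquotient $W$ is faithful on $\pi_1(\Sigma)$, and the fibre acts by a nontrivial unipotent matrix. Hence $\rho$ is faithful.

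The fixed plane of a maximal peripheral subgroup lies in the invariant subspace $\K\oplus W$. Its image in $W$ is the line fixed by that subgroup. Distinct cusps of a Fuchsian group give distinct lines, which proves the last assertion.
\end{proof}

\section{Cohomology classes on hyperbolic pieces}\label{sec:hyp}

Throughout this section and the next, $N$ is a hyperbolic piece with boundary tori $T_1,\dots,T_k$. We begin with rational classes, which can be prescribed by Dehn filling.

\begin{lemma}\label{lem:rational}
Let $\nu_i\in H^1(T_i;\Q)$ be nonzero classes. There are a finite cover $N'$ and a class $x\in H^1(N';\Q)$ whose restriction to each boundary torus over $T_i$ is a nonzero multiple of $\nu_i$.
\end{lemma}

\begin{proof}
Let $s_i$ be the simple closed curve on which $\nu_i$ vanishes, and let $\Lambda$ be as in (P3). Let $P_i\le\Lambda$ be the image of $\pi_1(T_i)$. By (P3) there is a normal subgroup $K\le\Lambda$ of finite index such that, for each $i$, some class in $H^1(K;\Q)$ is nonzero on $K\cap P_i$. By normality the same holds for every conjugate of $P_i$.

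These conjugates fall into finitely many $K$-conjugacy classes. So a generic class in $H^1(K;\Q)$ is nonzero on the intersection of $K$ with each of them. Let $N'$ be the cover corresponding to $K$, and let $x$ be the pull-back of such a class. On a torus over $T_i$, the class $x$ is nonzero and vanishes on a power of $s_i$.
\end{proof}

\begin{definition}
A class $\theta\in H^1(N;\Z)$ is \emph{admissible} if it is nonzero on every boundary torus and its kernel is not finitely generated.
\end{definition}

An admissible class remains admissible in every finite cover.

\begin{lemma}\label{lem:admissible}
Some finite cover of $N$ has an admissible class. If $\theta$ is admissible, then every finitely generated subgroup of $\ker\theta$ is geometrically finite.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:rational} to two families of classes that are linearly independent on each $T_i$, and pass to a common cover. We may then assume that $H^1(N;\R)\to H^1(T;\R)$ is onto for every boundary torus $T$. So the classes that vanish on $T$ form a subspace of codimension two.

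Take a face of the Thurston ball whose dimension is one less than the top dimension. The cone over it is rational and has codimension one in $H^1(N;\R)$. Hence it contains an integral class that vanishes on no boundary torus. By (P4), this class is admissible.

Suppose that a finitely generated subgroup of $\ker\theta$ is not geometrically finite. By (P5), $\theta$ vanishes on the fibre group of some finite cover that fibres. This fibre group then has finite index in $\ker\theta$, so $\theta$ is not admissible.
\end{proof}

\paragraph{Itineraries.} Fix an admissible class $\theta$. Represent it by a smooth map $N\to S^1$ that is a fibration on each boundary torus, and let $R$ be the preimage of a regular value. This is a transversely oriented surface dual to $\theta$. It meets each boundary torus in a nonempty family of parallel essential curves, all with the same transverse orientation.

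Let $N_1\to N$ be a finite cover, let $R_1$ be the preimage of $R$, and let $E$ be the set of components of $R_1$. Start in one of the annuli into which $R_1$ cuts a boundary torus $T$ of $N_1$. Moving across $T$ in the positive direction, we meet components $\lambda(0),\lambda(1),\dots$ of $R_1$. We call the periodic sequence $\lambda$, with values in $E$, an \emph{itinerary} of $T$.

\begin{lemma}\label{lem:separate}
There is a finite cover $N_1\to N$ in which any two boundary tori with a common itinerary cover the same torus of $N$.
\end{lemma}

\begin{proof}
Put $G=\pi_1(N)$, and consider the components of the preimage of $R$ in the universal cover. Their stabilizers are finitely generated and lie in $\ker\theta$. By Lemma~\ref{lem:admissible} they are geometrically finite.

Let $B$ be a boundary plane of the universal cover, with stabilizer $P\cong\Z^2$, and let $\mu$ generate $P\cap\ker\theta$. The components that meet $B$, taken in order, form a sequence $(e_i)_{i\in\Z}$. We have $pe_i=e_{i+\theta(p)}$ for $p\in P$, and $\Stab(e_i)\cap P=\langle\mu\rangle$.

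Work in the upper half-space, with $P$ fixing $\infty$. By geometric finiteness, $\langle\mu\rangle$ acts cocompactly on the limit set of $\Stab(e_i)$ with $\infty$ removed. So this set lies in a strip parallel to $\mu$. If $p\in P$ and $\theta(p)$ is large, then $p$ moves the strip off itself. The limit set of $\Stab(e_i)\cap\Stab(pe_i)$ is then $\{\infty\}$, so this group lies in $P$. As there are finitely many orbits of pairs $(B,i)$, we can fix $j>0$ such that
\[
\Stab(e_i)\cap\Stab(e_{i+j})=\langle\mu\rangle\qquad\text{for all $B$ and $i$.}
\]
In particular the pair $(e_i,e_{i+j})$ determines $B$. These pairs form finitely many $G$-orbits, and each orbit determines a boundary torus of $N$.

Let $(e,e')$ and $(f,f')$ represent distinct orbits. We claim that there is a normal subgroup $K$ of finite index for which no $\gamma\in G$ satisfies
\begin{equation}\label{eq:pair}
\gamma f\in Ke\quad\text{and}\quad\gamma f'\in Ke'.
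\end{equation}
This is clear unless $f\in Ge$ and $f'\in Ge'$. So assume that $f=e$ and $f'=ge'$, and put $A=\Stab(e)$ and $A'=\Stab(e')$. Since the orbits are distinct, $g\notin AA'$. By (P6), choose $K$ with $g\notin AA'K$. Now \eqref{eq:pair} would give $\gamma\in KA$ and $\gamma g\in KA'$, hence $g\in AA'K$. This proves the claim.

Intersect these subgroups over all pairs of distinct orbits, and let $N_1$ be the corresponding cover. If two itineraries in $N_1$ agree in positions $0$ and $j$, they come from pairs in the same $G$-orbit. So their tori cover the same torus of $N$.
\end{proof}

\section{Prescribed boundary values}\label{sec:values}

We now prove Theorem~\ref{thm:boundary}. The boundary tori will be controlled one itinerary at a time, by means of the following lemma.

\begin{lemma}\label{lem:words}
Let $E$ be a finite set, and let $\mathcal L$ be a set of sequences $\lambda(0),\lambda(1),\dots$ in $E$ with a common period $h$. Let $A$ be a perfect group and let $t\colon\mathcal L\to A$ be any map. Then there are a positive multiple $n$ of $h$ and elements $g_{i,e}\in A$, for $0\le i<n$ and $e\in E$, such that
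\[
t(\lambda)=g_{0,\lambda(0)}\,g_{1,\lambda(1)}\cdots g_{n-1,\lambda(n-1)}\qquad\text{for all }\lambda\in\mathcal L .
\]
\end{lemma}

\begin{proof}
Call a map $\mathcal L\to A$ \emph{realizable} if it has this form. By periodicity, concatenation shows that a pointwise product of realizable maps is realizable.

For $S\subset\mathcal L$ and $a\in A$, let $a_S$ be the map equal to $a$ on $S$ and to $1$ elsewhere. Call $S$ \emph{good} if $a_S$ is realizable for all $a\in A$. The sets $\{\lambda:\lambda(i)=e\}$, for $0\le i<h$, are good. Since $[a_S,b_{S'}]=[a,b]_{S\cap S'}$ and $A$ is perfect, the intersection of two good sets is good. Hence all singletons are good. As $\mathcal L$ is finite, every map is realizable.
\end{proof}

\begin{prop}\label{prop:pattern}
Let $\theta$ be an admissible class on $N$, let $X$ be a finite set with $|X|\geq5$, and let $V$ be a finite-dimensional complex vector space. For each boundary torus $T$ of $N$, let $c_T\colon X\to V$ satisfy $\sum_{u\in X}c_T(u)=0$.

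Then there are a finite cover $N'$, a label $\ell(T')\in X$ for each boundary torus $T'$ of $N'$, and a class $z\in H^1(N';V)$ such that
\[
z|_{T'}=c_T(\ell(T'))\,\theta|_{T'}\qquad\text{whenever $T'$ covers $T$.}
\]
\end{prop}

\begin{proof}
Let $A$ be the group of permutations of $X\times V$ of the form
\[
(u,v)\mapsto(u\pi,\,v+c(u)),\qquad\pi\in\Alt(X),\quad c\colon X\to V,\quad\sum_uc(u)=0,
\]
acting on the right. It is the semidirect product of $\Alt(X)$ with the space of maps of sum zero.

We check that $A$ is perfect. The group $\Alt(X)$ is perfect. The maps of sum zero are spanned by the $(\delta_u-\delta_{u'})v$, with $u\ne u'$ and $v\in V$. Such a map is the difference between $(\delta_{u'}-\delta_{u''})v$, for a third point $u''$, and its image under a three-cycle that sends $u'$ to $u$ and fixes $u''$. So it is a commutator in $A$.

Let $N_1$ be given by Lemma~\ref{lem:separate}. Let $E$ be the set of components of $R_1$, and let $\mathcal L$ be the set of all itineraries. Let $h$ be a common multiple of the numbers of curves in which $R_1$ meets the boundary tori of $N_1$. Each $\lambda\in\mathcal L$ determines a boundary torus $T$ of $N$, and we define $t(\lambda)\in A$ by $\pi=1$ and $c=c_T$. Lemma~\ref{lem:words} gives $n$ and elements $g_{i,e}$, with components $\pi_{i,e}$ and $c_{i,e}$.

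Cut $N_1$ along $R_1$ and take copies of the result, indexed by $(i,u)\in\Z/n\times X$. For each $e\in E$, glue the negative side of $e$ in the copy $(i,u)$ to the positive side of $e$ in the copy $(i+1,u\pi_{i,e})$. Give this lift of $e$ the weight $c_{i,e}(u)\in V$. We obtain a finite cover of $N_1$, and we let $N'$ be one of its components. The weighted sum of the lifts is dual to a class $z_0\in H^1(N';V)$.

Let $T'$ be a boundary torus of $N'$, covering the torus $T$ of $N$. As we move across $T'$, the index $i$ increases by one at each crossing. So $T'$ contains an annulus that lies in a copy $(0,u)$. Choose one and set $\ell(T')=u$. Let $\lambda$ be the itinerary that starts at its image in $N_1$.

After $n$ crossings we are over the same annulus of $N_1$, because $h$ divides $n$. The copy that we reach and the total weight that we cross are given by
\[
(u,0)\,g_{0,\lambda(0)}\cdots g_{n-1,\lambda(n-1)}=(u,0)\,t(\lambda)=(u,c_T(u)).
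\]
So the path closes up to a loop in $T'$ on which $\theta=n$ and $z_0=c_T(u)$. Both classes vanish on the core of the annulus, and these two loops span $H_1(T';\Q)$. Hence $z=z_0/n$ has the required restrictions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
The hypotheses pass to finite covers. By Lemma~\ref{lem:admissible} we may therefore assume that $N$ has an admissible class $\theta$. Let $\mu_i$ generate the kernel of $\theta$ on $\pi_1(T_i)$. If $\xi_i$ is injective, scale it so that $\xi_i(\mu_i)=1$. This changes its Galois conjugates only by nonzero scalars.

The mean
\[
\nu_i=\frac1{|X|}\sum_{g\in X}g\xi_i
\]
is a rational class. It is nonzero, since either $\nu_i=\xi_i$ or $\nu_i(\mu_i)=1$. In both cases $g\xi_i-\nu_i$ vanishes on $\mu_i$. Hence
\begin{equation}\label{eq:mean}
g\xi_i=\nu_i+c_i(g)\,\theta|_{T_i},\qquad\text{with }c_i(g)\in\C\text{ and }\sum_{g\in X}c_i(g)=0 .
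\end{equation}

By Lemma~\ref{lem:rational} there are a finite cover $\bar N$ and a class $x\in H^1(\bar N;\Q)$ with $x|_T=p_T\nu_i$ and $p_T\neq0$, for every boundary torus $T$ of $\bar N$ over $T_i$. Apply Proposition~\ref{prop:pattern} to $\bar N$ and $\theta$, with $V=\C^X$ and
\[
c_T(u)=\bigl(p_T\,c_i(ru)\bigr)_{r\in X}.
\]
We obtain a cover $N'$, labels $\ell$, and a class $z=(z_r)_{r\in X}$. Put $y_r=x+z_r$. If $T'$ covers $T$ and $T$ covers $T_i$, then \eqref{eq:mean} gives
\[
y_r|_{T'}=p_T\bigl(\nu_i+c_i(r\ell(T'))\,\theta\bigr)=p_T\cdot r\ell(T')\,\xi_i .\qedhere
\]
\end{proof}

\section{The embedding}\label{sec:embedding}

We first assemble the pieces of a non-geometric manifold, and then reduce the general case to this one.

\begin{prop}\label{prop:nongeometric}
Let $M$ be a closed orientable prime three-manifold that is not geometric. Then $\pi_1(M)$ virtually embeds in $\SL_4(\C)$. If $M$ has no hyperbolic piece, then $\pi_1(M)$ virtually embeds in $\SL_4(\R)$.
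\end{prop}

\begin{proof}
We pass to finite covers of $M$ three times.

\emph{First cover.} By (P1), (P2) and the last paragraph of Section~\ref{sec:prelim}, we may assume that each piece $N_v$ is a hyperbolic piece or a product piece, and that it has a two-dimensional representation $W_v$ with unipotent peripheral elements. For a hyperbolic piece, $W_v$ is a lift of the holonomy. For a product piece, it is a lift of the holonomy of the base surface.

Choose a finite Galois extension $\kk\subset\C$ of $\Q$, with group $X$ of order at least five, over which the $W_v$ of all hyperbolic pieces are defined. On each boundary torus $T$ of $N_v$, the representation $W_v$ is equivalent to $U(\xi_{v,T})$, where:
\begin{itemize}
\item if $N_v$ is hyperbolic, $\xi_{v,T}\colon\pi_1(T)\to\kk$ is injective;
\item if $N_v$ is a product, $\xi_{v,T}$ is a nonzero rational class that vanishes on the fibre.
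\end{itemize}
Here the two sides of a JSJ torus count as different boundary tori, even if they belong to the same piece.

For $g\in X$, let $gW_v$ be the Galois conjugate of $W_v$ if $N_v$ is hyperbolic, and put $gW_v=W_v$ otherwise. In both cases $gW_v$ restricts to $U(g\xi_{v,T})$ on $T$, up to equivalence.

\emph{Second cover.} Apply Theorem~\ref{thm:boundary} to each hyperbolic piece $N_v$, using on each boundary torus $T$ the class $\xi_{w,T}$ of the piece $N_w$ on the other side. By (P2), we can pass to a finite cover of $M$ whose pieces cover the manifolds obtained in this way. We pull back all the data and keep the notation.

Now each boundary torus $T$ of a hyperbolic piece $N_v$ has a label $\ell(v,T)\in X$. There are classes $y_{v,r}\in H^1(N_v;\C)$, for $r\in X$, such that
\begin{equation}\label{eq:y}
y_{v,r}|_T\ \text{ is a nonzero multiple of }\ r\ell(v,T)\,\xi_{w,T}.
\end{equation}
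For a product piece we set $\ell(v,T)=1$.

\emph{Third cover.} Take a copy $(v,g,r)$ of $N_v$ for each $(g,r)\in X\times X$. If $T$ joins $N_v$ to $N_w$, glue $(v,g,r)$ to $(w,g',r')$ along $T$ when
\begin{equation}\label{eq:match}
g'=r\,\ell(v,T)\qquad\text{and}\qquad g=r'\,\ell(w,T).
\end{equation}
These equations define a bijection $(g,r)\mapsto(g',r')$ of $X\times X$. So we obtain a finite cover of $M$. Let $M'$ be one of its components.

\emph{The representations.} To a hyperbolic piece $(v,g,r)$ of $M'$ assign
\[
gW_v\oplus U(y_{v,r}).
\]
It is faithful. Distinct maximal peripheral subgroups fix distinct lines in $W_v$, hence also in $gW_v$. So they have distinct fixed planes.

To a product piece $(v,g,r)$ assign the representation of Proposition~\ref{prop:seifert}, with $\eta_T=g'\xi_{w,T}$, where $(w,g',r')$ is the neighbour across $T$. The class $\eta_T$ is nonzero on the fibre of $N_v$. Indeed, it is injective if $N_w$ is hyperbolic, and otherwise the two fibres are not parallel by (P1).

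Consider a torus $T$ that joins $(v,g,r)$ to $(w,g',r')$. By \eqref{eq:y} and \eqref{eq:match}, the representations on both sides restrict, up to equivalence, to
\[
U(g\xi_{v,T})\oplus U(g'\xi_{w,T}).
\]
So Proposition~\ref{prop:glue} applies to $\pi_1(M')$. If there is no hyperbolic piece, all the classes $\xi_{v,T}$ are rational, and Propositions~\ref{prop:seifert} and~\ref{prop:glue} can be used with $\K=\R$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:real}]
By Scott's core theorem \cite{Sco}, a finitely generated three-manifold group is the group of a compact three-manifold $M$. Passing to a double cover, we may assume that $M$ is orientable. If $\partial M\neq\emptyset$, then $M$ is a retract of its double, so its group embeds in the group of the double. Hence we may assume that $M$ is closed, and by Corollary~\ref{cor:free} that it is prime.

In view of Proposition~\ref{prop:nongeometric}, it remains to check that the group of a closed geometric manifold virtually embeds in $\SL_4(\R)$.
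\begin{itemize}
\item For $S^3$, $S^2\times\R$ and $\mathbf E^3$, the group is virtually free abelian of rank at most three.
\item For Nil, it is virtually a group of unitriangular $3\times3$ matrices. For Sol, it is virtually $\Z^2\rtimes\Z\le\SL_3(\Z)$.
\item For $\mathbf H^3$, it lies in $\mathrm{SO}(3,1)$.
\item For $\mathbf H^2\times\R$ and $\widetilde{\SL}_2$, a finite cover is an oriented circle bundle over a closed hyperbolic surface, and Proposition~\ref{prop:seifert} applies with $k=0$.\qedhere
\end{itemize}
\end{proof}

\section{Necessary dimension}\label{sec:lower}

The lower bound combines two known observations, on eigenvalues of central commutators (see \cite{Dou}) and on centralizers in dimension three (see \cite{But16}). We include the short argument.

\begin{prop}\label{prop:lower}
Let $M$ be the unit tangent bundle of a closed orientable hyperbolic surface. Then $\pi_1(M)$ does not virtually embed in $\GL_3(F)$, for any field $F$.
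\end{prop}

\begin{proof}
A subgroup $G$ of finite index is the group of a circle bundle with nonzero Euler number over a closed hyperbolic surface. So $G$ is not solvable, and $[G,G]$ contains a central element $z$ of infinite order.

Suppose that $G\le\GL_3(F)$, with $F$ algebraically closed. The group $G$ preserves each generalized eigenspace of $z$, so $z$ has determinant one on each of them. Hence the eigenvalues of $z$ are roots of unity, and some power $u\neq1$ of $z$ is unipotent.

If $(u-1)^2\neq0$, the images of $(u-1)^2$ and $u-1$ form a complete flag. Otherwise the image and the kernel of $u-1$ do. In both cases $G$ preserves this flag and is solvable, which is a contradiction.
\end{proof}

\section{An example}\label{sec:example}

Let $N$ and $N^*$ be two copies of the exterior of the figure-eight knot. Glue them along a torus $T$ so that the meridian of each is the longitude of the other, and call the result $M$. Let $m,l$ be the meridian and the longitude of $N$. The holonomies are defined over $\Q(\sqrt{-3})$. Up to signs, the holonomy of $N^*$ acts on $T$ through the class $\eta$ with
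\[
\eta(l)=1,\qquad\eta(m)=2\sqrt{-3}.
\]

No finite cover $N'$ of $N$ has a class $y$ that restricts to a nonzero multiple of $\eta$ on every boundary torus. Indeed, suppose that $y|_{T'}=p_{T'}\eta$, and let $d_{T'}$ be the degree of $T'\to T$. By Stokes' theorem,
\[
0=\int_{\partial N'}y\wedge\bar y=\Bigl(\sum_{T'}d_{T'}\,|p_{T'}|^2\Bigr)\int_T\eta\wedge\bar\eta .
\]
The last integral is nonzero, so all the $p_{T'}$ vanish. Thus the labels in Theorem~\ref{thm:boundary} cannot be dispensed with. What that theorem provides is a class that is a multiple of $\eta$ on some boundary tori and a multiple of $\bar\eta$ on the others.

Accordingly, in the cover $M'$ of Section~\ref{sec:embedding}, some pieces over $N^*$ carry the holonomy and others carry its complex conjugate. The same holds for $N$. The dual graph of $M'$ is bipartite, so the gluing maps in Proposition~\ref{prop:glue} can be chosen block diagonal, and the initial representation is a sum
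\[
\rho_0=\alpha\oplus\beta
\]
of two representations of dimension two. The summand $\alpha$ is faithful on the pieces over $N$ and unipotent on those over $N^*$, while for $\beta$ the roles are exchanged. Lemma~\ref{lem:bend} deforms this sum into a faithful representation of $\pi_1(M')$.

\end{document}
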